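\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Pf{\noindent{\bf Proof.\ \,}}
\def\eop{\hfill$\square$\medskip}
\def\B{{\mathbb B}}
\def\D{{\cal D}}
\def\A{{\cal A}}
\def\VB{V\!B^{\natural}}
\def\V{V^{\natural}}
\def\tr{\mathop{\rm tr}}
\def\Sym{\mathop{\rm Sym}\nolimits}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{The Uniqueness of the unitary\\ shorter Moonshine Module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the usual regularity assumptions, every unitary self-dual vertex operator superalgebra of central charge $23\frac12$ without vectors of weight $\frac12$ and~$1$ is isomorphic to the shorter Moonshine module. Its automorphism group is therefore the direct product of the Baby Monster and a group of order~$2$.
\end{abstract}

\section{Introduction}

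H\"ohn constructed the {\it shorter Moonshine module\/} $\VB$ in~\cite{H1} and proved in~\cite{H2} that its automorphism group is $2\times\B$, where $\B$ is the Baby Monster. One expects $\VB$ to be the only self-dual vertex operator superalgebra of central charge $23\frac12$ without vectors of weight $\frac12$ and~$1$. The classification of H\"ohn and M\"oller~\cite{HM} is complete only under this assumption. We prove it in the unitary case, so that the Baby Monster symmetry follows from numerical conditions alone.

\begin{thm}\label{main}
Let $W$ be a nice unitary self-dual vertex operator superalgebra of central charge $23\frac12$ with $W_{1/2}=W_1=0$. Then $W\cong\VB$. In particular, ${\rm Aut}(W)\cong 2\times\B$.
\end{thm}
As in~\cite{HM}, {\it nice\/} means strongly rational, with positive weights on all other irreducible untwisted or canonically twisted modules.

\smallskip
The remainder of the introduction explains the relation to the Moonshine module $\V$ and to earlier work. An {\it Ising vector\/} is a Virasoro element generating $L(\frac12,0)$. We will deduce Theorem~\ref{main} from the following result.

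\begin{thm}\label{monster}
Let $V$ be a strongly rational self-dual vertex operator algebra of central charge $24$ with $V_1=0$. Let $e\in V$ be an Ising vector with Miyamoto involution~$\tau$. Assume that $V^\tau$ has a real form which contains $e$ and on which the invariant bilinear form is positive definite. Then $V\cong\V$.
\end{thm}
The last assumption holds if $V$ is unitary and $e$ is real.

The proof occupies the second section and has three steps. First we show that identities between weight~$2$ tensors of small genus carry over from $\V$ to~$V$. Next we encode the $13571955000$ transpositions of $\B$ in a family of commuting operators, given by a formula of genus~$1$. Finally, the joint eigenvectors of the corresponding operators for $V$ yield two orthogonal Ising vectors, and these lead to the Leech lattice.

\bigskip
Frenkel, Lepowsky and Meurman conjectured that $\V$ is determined by self-duality, $c=24$ and $V_1=0$~\cite{FLM}. This is known if $V_2$ is isomorphic to the Griess algebra~\cite{DGL}, or if $V$ contains $48$ mutually orthogonal Ising vectors~\cite{LY}. Theorem~\ref{monster} needs one Ising vector.

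The idea of comparing higher genus partition functions by means of slopes of divisors on $\overline M_g$ is taken from Carpi and Codogni~\cite{CC}. Their approach to uniqueness assumes, among other things, that these slopes exceed $6$ for all~$g$. Bakker and Grushevsky have since shown that they tend to zero~\cite{BG}. We work on spin curves and need only $g\le11$. Our genus~$1$ lemma is a form of the trace formulas of Norton and Matsuo~\cite{Ma} and of H\"ohn's conformal designs~\cite{H3}. Recovering points from commuting multiplication operators is familiar from moment problems~\cite{CF}. The closing orbifold argument follows an idea of Tuite~\cite{Tu}.

\smallskip
For $V$ and $e$ as in Theorem~\ref{monster} one has
\begin{equation}\label{dec}
V=W_{(0)}\otimes L(\tfrac12,0)\ \oplus\ W_{(1)}\otimes L(\tfrac12,\tfrac12)\ \oplus\ W_{(2)}\otimes L(\tfrac12,\tfrac1{16}).
\end{equation}
Here $W=W_{(0)}\oplus W_{(1)}$ is a vertex operator superalgebra with $W_{1/2}=W_1=0$. The algebra $V^\tau$ is the even part of $W\otimes F$, where $F$ is generated by one free fermion~$\psi$ (see~\cite{H1,Ya}). For $V=\V$ one obtains $W=\VB$.

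\medskip
{\it Remarks:\/} By Theorem~\ref{main}, the list of $969$ superalgebras of central charge $24$ in~\cite{HM} contains all the unitary ones.

We do not remove the unitarity assumption. Nor do we prove the full conjecture of~\cite{FLM}, for which one would still have to find a first Ising vector.

\section{Proof of the Theorems}

We give $V_2$ the product $uv=u_{(1)}v$. Half of an Ising vector is called an {\it axis}. Put $a=e/2$ and scale the invariant form so that $(a,a)=1$. Let $X=W_{3/2}\otimes\psi$ and $U=W_2$ be the eigenspaces of $a$ for the eigenvalues $\frac14$ and~$0$. The identity $1_U$ of $U$ has norm $(1_U,1_U)=47$ and acts on $X$ as~$\frac34$. Its orthogonal complement in $U$ is denoted by~$U_0$. For $u\in U$ let $\hat u$ be multiplication by $u$ on~$X$. Define $[x,y]\in U$ for $x$, $y\in X$ by
$$xy=\tfrac14(x,y)\,a+\tfrac3{112}[x,y].$$
Then $([x,y],1_U)=28(x,y)$, and $[x,y]$ is a fixed non-zero multiple of the product $x_{(0)}y$ in~$W$. For an operator $A$ on $X$ put $[A]=\sum_i[Ae_i,e_i]$, with $(e_i)$ an orthonormal basis.

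Since $W_1=0$, in $W$ we have $x_{(0)}y=y_{(0)}x$ and $(x_{(0)}y)_{(1)}z=x_{(1)}y_{(0)}z$. Hence
$$Q(x,y,z,w)=([x,y]z,w)=\tfrac3{112}([x,y],[z,w])$$
is totally symmetric. We write $Q(y)=Q(y,y,y,y)$. For $T=y_{(0)}y$, the relation $2y_{(0)}^2=T_{(0)}$ and skew symmetry give $T_{(0)}y=\frac23L_{-1}T_{(1)}y$. Commuting $T_{(1)}$ past $y_{(0)}$ then gives
\begin{equation}\label{jac}
[y,y]^2=\tfrac43\,[\,y,[y,y]y\,].
\end{equation}

\bigskip\noindent
{\it First step: tensors of small genus.}

\smallskip
We use the following facts about conformal blocks \cite{DGT,Gui,CC}. On a compact Riemann surface $C$ with marked points and local coordinates, $V$ has correlators $\langle v_1,\ldots,v_n\rangle_C$ with values in $\lambda^{12}$, where $\lambda=\det H^0(C,\omega_C)$. They are holomorphic in families and are the usual ones in genus~$0$. They are compatible with insertion of the vacuum, operator products and changes of coordinates. If $C_q$ is obtained by sewing $zz'=q$ from a surface $\tilde C$ with one or two components, then
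\begin{equation}\label{sew}
\langle\ldots\rangle_{C_q}=\phi\cdot\sum_{n\ge0}q^n\sum_i\langle\ldots,v_{n,i},v_n^i\rangle_{\tilde C}
\end{equation}
with dual bases of $V_n$. The identification $\phi$ of the Hodge lines is holomorphic and invertible at $q=0$. It is determined by the projective connection, which depends only on the central charge. Thus it is the same for $V$ and~$\V$.

We treat $V$ and $\V$, each with its chosen Ising vector, simultaneously. A {\it tensor\/} is a pair $t=(t',t^\natural)$ of multilinear forms, one for $V$ and one for $\V$. Each argument, or {\it leg}, ranges over $X$ or over~$U$. The {\it cost\/} of $t$ is the number of $X$-legs plus twice the number of $U$-legs. For given legs, let $\D_g$ be the span of the tensors
$$(v_1,\ldots,v_n)\longmapsto\langle v_1,\ldots,v_n,e,\ldots,e\rangle_C,$$
with $C$ of genus at most $g$ and any number of insertions of~$e$. Its elements are said to have {\it genus at most~$g$}.

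The forms $(u,v)$, $(uv,w)$ and $(1_U,u)$ have genus~$0$. Contour integrals of $e$ around the neck of $C_q$ realize any polynomial in $e_{(1)}$, in particular the projections of $V_2$ onto $X$ and~$U$. The coefficients of $q^0$ and $q^2$ in (\ref{sew}) therefore give the following rules.
\begin{itemize}
\item Genera add when two tensors are multiplied or are glued along one leg.
\item Contracting two legs of one tensor raises the genus by at most~$1$.
\end{itemize}
So a connected diagram of products with $g$ independent cycles defines an element of~$\D_g$. We call $t$ {\it real\/} if it is a real linear combination of such diagrams.

We argue by duality. A {\it test vector\/} $\xi$ is an element of the direct sum of the two tensor products on which $t'$ and $t^\natural$ are defined. Tensors and correlators are evaluated on $\xi$ by adding the two values.

Let $a_1,\ldots,a_n\in W$ be homogeneous, an even number of them odd. Place them at points $z_1,\ldots,z_n$, and place $a_0={\bf1}$ at a further point~$z_0$. For $f_i\in F$ of the same parity as $a_i$,
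$$\Psi(f_0,\ldots,f_n)=\langle a_0\otimes f_0,\ldots,a_n\otimes f_n\rangle_C$$
is a conformal block for $L(\frac12,0)$. By factorization~\cite{DGT}, these blocks form a space of dimension $2^{g-1}(2^g+1)$. This is the number of even theta characteristics $\alpha$ of~$C$. If $H^0(\alpha)=0$, let $\beta_\alpha$ be the free fermion block given by Wick's rule with the Szeg\H o kernel of~$\alpha$, so that $\beta_\alpha({\bf1},\ldots,{\bf1})=1$. Near an irreducible curve with one node, we call $\alpha$ {\it Ramond\/} if it is fixed by the Dehn twist around the vanishing cycle.

\begin{lem}\label{spin}
If no even $\alpha$ has a section, then $\Psi=\sum_\alpha Z_\alpha(a_1,\ldots,a_n)\beta_\alpha$ with unique $Z_\alpha\in\lambda^{12}$. For $n=0$ the $Z_\alpha$ extend holomorphically to all smooth even spin curves.

Suppose that $\Psi$ vanishes identically on $\xi$ in genus $g-1$. Then, at a general irreducible nodal curve of genus~$g$, we have $Z_\alpha(\xi)=O(q^{3/2})$ for all $\alpha$, and $Z_\alpha(\xi)=O(q^2)$ for Ramond~$\alpha$.
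\end{lem}
\Pf Put $f_i={\bf1}$ or $\psi$ for $i\ge1$, and regard $\Psi$ and $\beta_\alpha\ne0$ as linear forms on the copy of $F$ at~$z_0$. Germs of meromorphic half-differentials at $z_0$ act on $F$ as a Clifford algebra for the residue pairing. Let $\Lambda_\alpha$ be the space of sections of $\alpha$ with a pole only at $z_0$ and with zeros at $z_1,\ldots,z_n$. It is infinite-dimensional and isotropic, and $\beta_\alpha\circ f=0$ for $f\in\Lambda_\alpha$. By Serre duality $\Lambda_\alpha^\perp$ consists of meromorphic sections of~$\alpha$. Hence it meets $\Lambda_\gamma$ trivially for $\gamma\ne\alpha$.

Fix $\alpha$. Choose successively, for all even $\gamma\ne\alpha$, mutually orthogonal $f_\gamma\in\Lambda_\gamma$ which are linearly independent modulo $\Lambda_\alpha^\perp$. Then choose $l_\gamma\in\Lambda_\alpha$ with $D=\det((f_\gamma,l_{\gamma'}))\ne0$. The operator $E=\prod f_\gamma\prod l_\gamma$ satisfies $\beta_\gamma\circ E=0$ for $\gamma\neq\alpha$ and $\beta_\alpha\circ E=\pm D\beta_\alpha$. So the $\beta_\alpha$ form a basis, and
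$$\Psi\circ E=\pm D\,Z_\alpha\,\beta_\alpha .$$
These choices can be made holomorphically over a disc through any spin curve. For $n=0$, evaluation on the vacuum gives the extension.

Now let $q\to0$. Since $V_1=0$, formula (\ref{sew}) shows that $\Psi$ is $O(q^2)$ on~$\xi$. The form $\beta_\alpha$ has a finite non-zero limit. The spaces $\Lambda_\gamma$ are holomorphic in $q^{1/2}$. Their limits consist of sections of square roots of the canonical bundle of $\tilde C\setminus\{y,y'\}$, where $y$ and $y'$ lie over the node. Two different even $\gamma$ give the same square root only if the Dehn twist exchanges them. For Ramond $\alpha$ we can therefore arrange $D\ne0$ at $q=0$.

Otherwise $\alpha$ has exactly one partner $\alpha'$. For $f\in\Lambda_{\alpha'}$ and $l\in\Lambda_\alpha$, the residue theorem expresses $(f,l)$ as an integral over the vanishing cycle. Up to a non-zero constant it equals
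$$q^{1/2}\bigl(f(y)l(y')\pm f(y')l(y)\bigr)+O(q).$$
Choosing $f_{\alpha'}$ first, we can arrange that $D$ has order exactly~$\frac12$. \eop

By uniqueness, the $Z_\alpha$ obey the operator products and the coordinate changes of~$W$. A {\it reduction\/} of $\xi$ is obtained by repeating the following operations: replace two legs by a product $b_{(n)}c$ with $n\ge0$; apply $L_n$ with $n\ge1$ to a leg; delete a leg of weight~$0$. A leg formed from $k$ $X$-legs and $l$ $U$-legs has weight
\begin{equation}\label{wt}
h\le1+k/2+l.
\end{equation}
Suppose that $\xi$ is annihilated by $\D_{g-1}$ but not by $\D_g$. Among its reductions with $Z\not\equiv0$ in genus~$g$, choose one of least total weight. Call it $\eta$, and let $h_1,\ldots,h_j$ be the weights of its legs. By minimality there are no poles on the diagonals and no lower terms under coordinate changes. Thus:
\begin{itemize}
\item[$(*)$] $Z_\alpha(\eta)$ is a non-zero holomorphic section of $\lambda^{12}\otimes(\alpha^{2h_1}\boxtimes\cdots\boxtimes\alpha^{2h_j})$ with the vanishing orders of Lemma~\ref{spin}.
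\end{itemize}

Put $R(u_1,\ldots,u_4)=\tr_X(\hat u_1\hat u_2\hat u_3\hat u_4)$. An {\it $R$-diagram\/} is obtained by taking for each $u_i$ either a $U$-leg or the bracket of two $X$-legs.

\begin{lem}\label{one}
{\rm(a)} For cost less than $8$ one has $\D_1=\D_0$.

{\rm(b)} For cost $8$, $\D_1$ is spanned by $\D_0$ and the $R$-diagrams. The tensor $R$ is symmetric modulo $\D_0$.

{\rm(c)} For legs $X^6U$, joining two $X$-legs by a bracket maps $\D_1$ into $\D_1$.
\end{lem}
\Pf In genus $1$, the bundle $\alpha$ is non-trivial and $\alpha^2$ is trivial. So in $(*)$ all $h_i$ are integers, and $Z_\alpha(\eta)$ does not depend on the points. It is a modular form of weight $12+H$, where $H=\sum h_i$, for a subgroup of index~$3$ in ${\rm SL}_2({\bf Z})$. The two cusps have widths $2$ and~$1$, so it has at least $2\cdot\frac32+2=5$ zeros. The valence formula gives $H\ge8$. By (\ref{wt}), $H$ is at most the cost. Equality holds only if each leg of $\eta$ is a $U$-leg or a bracket. This proves~(a).

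For cost $8$ we get $H=8$, and the order at the cusp of width $2$ is exactly~$\frac32$. At this cusp, (\ref{dec}) shows that $Z_\alpha$ is an invertible factor times the graded trace of the vertex operators over~$W$. The coefficient of $q^{3/2}$ is the trace over~$X$. It is independent of the points, so it equals its constant term $R(\eta)$. Hence $R(\eta)\ne0$, which proves the first part of~(b). If $\xi$ has four $U$-legs and is annihilated by $\D_0$, then $Z$ vanishes on all its proper reductions. So $Z_\alpha(\xi)$ is independent of the points. It is then unchanged by permuting the legs, and so is $R(\xi)$.

For (c) it suffices to treat an $R$-diagram. By (b) we may assume that the two legs lie in the same bracket or in neighbouring brackets. Joining them closes a cycle with outgoing legs $U^2$ or $X^4U$. By (a) this cycle can be replaced by a tensor of genus~$0$. The result has genus at most~$1$. \eop

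\begin{prop}\label{closed}
The two components of a tensor of genus at most $11$ without legs are equal. Consequently, if $t\in\D_g$ is real with $n$ legs, $2g+n-1\le11$ and $t^\natural=0$, then $t'=0$.
\end{prop}
\Pf Take $\xi=(1,-1)$ and use induction on the genus. In genus $0$ only Virasoro correlators occur, and genus $1$ is Lemma~\ref{one}\,(a).

Let $2\le g\le11$. A non-zero section of $\lambda^m$ on $M_g$ which vanishes to order $n$ along the divisor $\delta_0$ of irreducible nodal curves satisfies $m/n\ge7$, and $m/n\geq10$ if $g=2$. Indeed, Lefschetz pencils on K3 surfaces have $\lambda=g+1$ and $\delta_0=6g+18$. They sweep out $M_g$ for $g\ne10$ by the results of Mori and Mukai. For $g=10$ they sweep out a divisor of class $7\lambda-\delta_0-\cdots$, which can be divided out (see~\cite{FP}).

Suppose that $Z_\alpha(\xi)\not\equiv0$. The moduli space of even spin curves is irreducible, so $\prod_\alpha Z_\alpha(\xi)\not\equiv0$. The proportion of $\alpha$ which are not Ramond is $\nu=(2^{g-1}+1)/(2^g+1)$. By Lemma~\ref{spin} the product has $m/n\le12/(2-\nu/2)$. This is $120/17<10$ for $g=2$ and at most $216/31<7$ for $g\ge3$, a contradiction.

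For the last assertion, glue two copies of $t$ along all legs. The result has genus at most $2g+n-1$. Its components are the squared norms of $t'$ and $t^\natural$, and the forms on the real spaces $X$ and $U$ are positive definite. \eop

\begin{lem}\label{three}
A tensor in $\D_3$ with legs $X^6U^2$ which is antisymmetric in the two $U$-legs lies in $\D_2$.
\end{lem}
\Pf Otherwise some test vector $\xi$, antisymmetric in the $U$-legs, has a reduction $\eta$ as in $(*)$ with $g=3$.

Let $S_m$ be the space of ternary forms of degree~$m$, and let ${\cal N}$ be the space of symmetric $4\times4$ matrices $A$ with entries in~$S_1$. The smooth quartics $f=\det A$, with the sheaves ${\rm coker}\,A\cong\alpha^3$, give all non-hyperelliptic even spin curves of genus~$3$. The discriminant of $f$ is $D_{30}^2D_{48}$, with irreducible factors of degrees $30$ and $48$ in $A$ (Salmon; see~\cite{PSV}, Sect.~7). Since $\alpha$ is single-valued around the simple factor, it is Ramond there. Hence $Z(\eta)$ is divisible by $D_{30}^3D_{48}^2$, which has degree $186$. The quotient extends over the locus where a marked point is a node, because that locus has codimension~$2$ and the sheaves are Cohen--Macaulay.

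The Poincar\'e residue $\varpi$ has degree $-4$ in~$A$. So $\lambda^{12}$ has a generator of degree $-144$. For integral $h$, the sections of $\alpha^{2h}$ are the elements of $S_h/fS_{h-4}$ multiplied by $\varpi^h$, of degree $-4h$. For $h=m+\frac32$ they are the elements of the cokernel of
$$A:{\bf C}^4\otimes S_{m-1}\longrightarrow{\bf C}^4\otimes S_m,$$
multiplied by a factor of degree $\frac32-4h$. Here we use that the product of two sections of ${\rm coker}\,A$ is given by the adjugate matrix, of degree~$3$.

On the pencil $A=(x_1+tx_2)\,{\rm id}$, these quotient bundles are extensions of line bundles of degree at most $h$ and $m$, respectively. By semicontinuity, the same bounds hold for line subbundles on a general pencil. For $h=2$, $3$ the bundles are trivial. A non-zero section therefore requires
$$\sum_i d(h_i)\ \ge\ 186-144=42,$$
where $d(2)=8$, $d(3)=12$, $d(h)=5h$ for integral $h\ge4$, and $d(h)=5h-3$ for $h\notin{\bf Z}$.

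For $\xi$ itself the sum is $6\cdot\frac92+2\cdot8=43$. By (\ref{wt}), forming a leg of weight $h\ge\frac52$ lowers it by at least $8(h-1)-d(h)\ge\frac52$. Forming a leg of weight $0$, $\frac32$ or $2$ lowers it by at least~$8$, except that a bracket of two $X$-legs lowers it by~$1$. So either $\eta=\xi$, or $\eta$ arises from $\xi$ by one bracket.

In the first case the quotient is a linear map ${\cal N}\to({\bf C}^4)^{\otimes6}\otimes\Lambda^2S_2$. In the second it is a constant in $({\bf C}^4)^{\otimes4}\otimes S_2\otimes\Lambda^2S_2$. It is equivariant for ${\rm SL}_3$, which acts trivially on~${\bf C}^4$. But $\Lambda^2S_2$ is irreducible of dimension~$15$, whereas ${\cal N}$ and $S_2$ have only constituents of dimensions $3$ and~$6$. So the quotient is zero, a contradiction. \eop

\begin{prop}\label{comm}
Let $M$ be a real tensor of genus at most $1$ with legs $X^6U$ which defines symmetric operators $M(u)$, $u\in U$, on $\Sym^3X$. If these operators commute for $\V$, then they commute for~$V$.
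\end{prop}
\Pf We show that $M(u)M(v)-M(v)M(u)$ lies in $\D_3$. It then lies in $\D_2$ by Lemma~\ref{three}. Since $2\cdot2+8-1=11$, Proposition~\ref{closed} completes the proof.

Expand $M$ as in Lemma~\ref{one}\,(b). A product with a factor of genus $0$ has genus at most~$3$. Consider a product of two $R$-diagrams. If one of them contains the bracket of two of the three contracted legs, then the product has genus at most $3$ by Lemma~\ref{one}\,(c). Modulo $\D_3$ there remains a multiple of the symmetrization, in the $x_i$ and in the $y_i$, of
$$\sum_{z_1,z_2,z_3}R([x_1,z_1],[x_2,z_2],u,[x_3,z_3])\ R([y_1,z_1],[y_2,z_2],v,[y_3,z_3]),$$
where the $z_i$ run through an orthonormal basis. It suffices to show that exchanging $x_1$ and $y_1$ does not change this tensor modulo $\D_3$. The same then holds for the indices $2$ and~$3$, and the three exchanges together amount to exchanging $u$ and~$v$.

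The diagram is a triangular prism. It has vertices $a_i$, $b_i$ of type~$Q$, which carry the legs $x_i$, $y_i$. Its edges are $a_ia_j$, $b_ib_j$ and $a_ib_i$, with $\hat u$ inserted in $a_2a_3$ and $\hat v$ in $b_2b_3$. Because $Q$ is totally symmetric, every $4$-cycle without insertions is a copy of~$R$. By Lemma~\ref{one}\,(b), its vertices may be reordered modulo~$\D_3$. Replace the cycle $a_1a_2b_2b_1$ by $a_1b_2a_2b_1$. In the resulting graph, replace the cycle $a_1b_1b_3a_3$ by $b_1a_1b_3a_3$. We obtain the prism with triangles $b_1a_2a_3$ and $a_1b_2b_3$, as required. \eop

\bigskip\noindent
{\it Second step: commuting operators for $\V$.}

\smallskip
In this step $V=\V$. The spaces $X$ and $U_0$ are irreducible $\B$-modules of dimensions $d=4371$ and $b=96255$. For the algebras of types $2A,\ldots,6A$ generated by two axes we refer to \cite{Sa,IPSS}.

By the multiplication table of type $2A$, the axes having inner product $\frac18$ with $a$ are of the form
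\begin{equation}\label{axis}
a_x=\tfrac18a+\tfrac1{32}p+\tfrac{\sqrt7}4x,\qquad p=[x,x],\quad (x,x)=1,\quad px=15x.
\end{equation}
Let ${\cal P}$ be the set of these vectors~$x$, and let $\tau_x$ be the Miyamoto involution of~$a_x$. The pairs $\pm x$ correspond to the $N=13571955000$ involutions of class $2A$ in~$\B$, on which $\B$ acts with rank~$5$ \cite{Hi,atlas}.

\begin{lem}\label{spec}
For $x\in{\cal P}$ one has $\hat p=14xx^T+P_x$, where $P_x$ is the projection of $X$ onto the fixed space of~$\tau_x$. If $y\in X$ and $P_xy=0$, then $[x,y]=0$.
\end{lem}
\Pf Let $y\perp x$ be a unit vector with $py=\mu y$. Then $\mu=\frac3{112}|[x,y]|^2$. If $\mu=0$, then $[x,y]=0$ and $a_xy=y/32$, so $\tau_xy=-y$. Let $\mu>0$. Linearizing (\ref{jac}) gives $p\,[x,y]=(5+\mu)[x,y]$. Thus $32a_x$ acts on the span of $y$ and $[x,y]$ with trace $6+2\mu$ and determinant $(\mu-1)(\mu-5)$. Its eigenvalues there lie in $\{0,1,8\}$. This forces $\mu=1$ with eigenvalues $0$ and~$8$, so $\tau_xy=y$. \eop

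We write $\equiv$ for congruence modulo $1_U$. By irreducibility, $[{\rm id}]$ is a multiple of~$1_U$, and pairing with $1_U$ gives $[{\rm id}]=2604\cdot1_U$. So the operator of $[x,y]$ has trace $1953\,(x,y)$. The map $u\mapsto[\hat u]$ has trace $1953\,d$ on $U$ and eigenvalue $1953$ on~$1_U$. Hence
\begin{equation}\label{lin}
[\hat u]\equiv\tfrac{266}3\,u .
\end{equation}
By Lemma~\ref{one}\,(a), $\tr(\hat u\hat v\hat w)$ is a combination of $(uv,w)$ and of products of inner products among $u$, $v$, $w$ and~$1_U$. Therefore
$$[\hat u\hat v]\equiv c_1\,uv+c_2\,\bigl((\tr\hat u)v+(\tr\hat v)u\bigr).$$
Taking $v=1_U$ gives $\frac43c_1+4371c_2=\frac{266}3$. Taking $u=v=p$, where $p^2=20p$ and $\hat p^2=\hat p+210xx^T$, gives $20c_1+3906c_2=\frac{266}3+210$. So
\begin{equation}\label{quad}
[\hat u^2]\equiv\tfrac{35}3\,u^2+\tfrac{28}{837}(\tr\hat u)\,u .
\end{equation}

For $x$, $x'\in{\cal P}$ put
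$$s=(x,x'),\quad m=Q(x,x,x',x'),\quad p'=[x',x'],\quad\sigma=p+p',\quad r=[x,x'],$$
and put $v=rx=px'$ and $v'=rx'=p'x$. From (\ref{axis}) we get
\begin{equation}\label{inner}
256\,(a_x,a_{\pm x'})=4+\tfrac{28}3m\pm112s .
\end{equation}
The $U$-component of $a_xa_{\pm x'}$ is $(pp'\pm12r)/1024$. Polarizing (\ref{jac}) gives
\begin{equation}\label{rr}
r^2=[x,v']+[x',v]-\tfrac12pp'.
\end{equation}

\begin{lem}\label{kernel}
The expressions
\begin{align*}
K(x,x')&=\tfrac1{864}\,s\,(1372s^2-35m+17),\\
k(x,x')&=\tfrac17[\hat r^3]-\tfrac14[v,v']-7s\bigl([x,v']+[x',v]\bigr)+\tfrac72s\sigma-\bigl(\tfrac7{12}+\tfrac{49}{18}m\bigr)r
\end{align*}
satisfy $K(x,x)=1$ and $k(x,x)\equiv192\,p$. For $x'\ne\pm x$ one has $K(x,x')=0$ and $k(x,x')\equiv0$.
\end{lem}

\begin{table}[t]
\caption{The five orbits of $\B$ on pairs, up to signs and modulo $1_U$}\label{tab}
{\small
$$\renewcommand{\arraystretch}{1.4}
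\begin{array}{c|c|cc|ccc}
 &256(a_x,a_{\pm x'})&s&m&\frac17[\hat r^3]&[v,v']&[x,v']+[x',v]\\ \hline
x'=x&256,\ 32&1&15&\frac{1478}3p&225p&30p\\
{\rm I}&32,\ 0&\frac17&\frac97&\sigma+\frac{28}3r&2\sigma+5r&\sigma+4r\\
{\rm II}&13,\ 5&\frac1{28}&\frac{15}{28}&\frac{\sigma+p''}{16}+\frac{35}{12}r&\frac{\sigma+p''}4+\frac32r&\frac12\sigma+2r\\
{\rm III}&8,\ 8&0&\frac37&2r&r&\hbox{not needed}\\
{\rm IV}&4,\ 4&0&0&0&0&0
\end{array}$$}
\end{table}

\Pf Both expressions are odd in $x$ and in~$x'$, and the assertions follow by substituting the values in Table~\ref{tab}. We verify these values. Types II and IV occur in the algebras $6A$ and $4B$ with central axis~$a$. Types I and III are exhibited in the last case below. Since the rank is~$5$, there are no others. The values of $s$ and $m$ come from~(\ref{inner}).

The first row follows from $\hat p^3=\hat p+3360xx^T$ and (\ref{lin}). In type IV we have $r=0$, since $m=\frac3{112}|r|^2$. In all cases, Lemma~\ref{spec} and the symmetry of $Q$ show that $\hat r$ vanishes on the kernels of $P_x$ and $P_{x'}$. So its image is fixed by $\tau_x$ and $\tau_{x'}$.

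\smallskip\noindent
{\it Type I.} Here $a_xa_{-x'}=0$ and $a_xa_{x'}=\frac18(a_x+a_{x'}-a'')$, where $a''$ is an axis with involution $\tau_x\tau_{x'}$. It is orthogonal to $a$, so it lies in~$U$. The $U$-components give $pp'=12r$ and $6r=\sigma-32a''$. Lemma~\ref{spec} gives $v=2x+x'$ and $v'=x+2x'$. So $\hat r$ has eigenvalues $3$ and $1$ on $x+x'$ and $x-x'$. On the rest of its image $\hat p=\hat p'=1$, and $a''$ has eigenvalues $0$ or~$\frac14$. There $\hat r$ has eigenvalues $\frac13$ or~$-1$. Hence
$$\hat r^3=-\tfrac23\hat r^2+\tfrac13\hat r+14(x+x')(x+x')^T+\tfrac79(x-x')(x-x')^T.$$
By (\ref{rr}), $r^2=\sigma-2r$. Now apply (\ref{lin}) and (\ref{quad}).

\smallskip\noindent
{\it Type II.} Put $x''=\tau_xx'$, $p''=[x'',x'']$ and $z=x+x'+x''$. Let $w\in U$ be the idempotent of the $3A$-algebra containing $a_x$, $a_{x'}$, $a_{x''}$. The products are
\begin{align*}
a_xa_{x'}&=\tfrac1{32}(2a_x+2a_{x'}+a_{x''})-\tfrac{135}{2048}w,\\
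a_xa_{-x'}&=\tfrac1{64}(a_x+a_{-x'}-a_{-x}-a_{x'}-a_{x''}-a_{-x''}+a)+\tfrac{45}{2048}w.
\end{align*}
They give $r=\frac1{12}(\sigma+p'')-\frac{15}4w$ and $pp'=\frac12(\sigma-p'')+6r$. By symmetry $r=[x,x'']=[x',x'']$. Lemma~\ref{spec} gives $v=v'=z/2$, and so $rz=\frac32z$.

On vectors orthogonal to $w$ and fixed by $\tau_x\tau_{x'}$, the eigenvalues of $w$ are $0$ and $\frac15$ (see~\cite{HLY}). On the rest of its image $\hat r=\frac14-\frac{15}4\hat w$ therefore has eigenvalues $\frac14$ or~$-\frac12$. Since $(z,z)=\frac{45}{14}$,
$$\hat r^3=-\tfrac14\hat r^2+\tfrac18\hat r+\tfrac76zz^T.$$
By (\ref{rr}), $r^2=\frac14(\sigma+p'')-r$. Again apply (\ref{lin}) and (\ref{quad}).

\smallskip\noindent
{\it Type III.} We use the Leech lattice description of $\V_2$ in~\cite{FLM}, with $E_\beta=e^\beta+e^{-\beta}$ for minimal vectors~$\beta$. Take $a=\frac1{32}\alpha(-1)^2+\frac18E_\alpha$. If $(\alpha,\beta)=2$, write $\beta=\frac12\alpha+\nu$, so that $(\nu,\nu)=3$. Then $\frac1{32}\beta(-1)^2+\frac18E_\beta$ is an axis $a_x$. The vector $x$ is the sum of $\frac1{8\sqrt7}\alpha(-1)\nu(-1)$ and a combination of $E_\beta$ and $E_{\alpha-\beta}$. Two such vectors $\beta$, $\beta'$ give type I if $(\beta,\beta')=2$. They give type III if $(\beta,\beta')=1$, that is, if $\nu\perp\nu'$. In the latter case $r=\frac13\nu(-1)\nu'(-1)$.

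The space $X$ has three parts. On the vectors $\alpha(-1)h(-1)$ with $h\perp\alpha$, the operator $\hat r$ exchanges $h=\nu$ and $h=\nu'$ and kills their orthogonal complement. On the combinations of $E_\mu$ and $E_{\alpha-\mu}$ with $(\alpha,\mu)=2$ it acts by $\frac13(\nu,\mu)(\nu',\mu)\in\{0,\pm\frac13\}$. On the twisted vectors $\alpha(-\frac12)\otimes t$ it vanishes. So $v=\frac1{8\sqrt7}\alpha(-1)\nu'(-1)$ has norm~$\frac37$, and similarly for~$v'$. We obtain $[v,v']=r$ and
$$\hat r^3=\tfrac19\hat r+\tfrac{56}{27}(vv'^T+v'v^T).$$
By (\ref{lin}), $[\hat r^3]\equiv14r$. \eop

Let $\A$ be the real algebra of operators on $X^{\otimes3}$ generated by the permutations and by the two operators on the first two factors given by the forms $Q(x,y,z,w)$ and $(x,y)(z,w)$. A word in these generators makes sense for both $V$ and~$\V$. By Lemma~\ref{one}\,(c), composition with such a word preserves $\D_1$ for the legs $X^6U$.

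\begin{prop}\label{ops}
There is a tensor $M$ as in Proposition~\ref{comm}, with $M(1_U)=0$, such that
$$M^\natural(u)=\sum_{\pm x\in{\cal P}}([x,x],u)\,\epsilon_x\epsilon_x^T\qquad(u\in U_0).$$
Here $x\mapsto\epsilon_x$ is odd and $\B$-equivariant, and the $\epsilon_x$ for different pairs $\pm x$ are orthonormal.
\end{prop}
\Pf After multiplying their terms by suitable powers of $(x,x)$ and $(x',x')$, the expressions $K$ and $k$ are cubic in each of $x$ and~$x'$. They define symmetric operators $K\in\A$ and $k(u)$ on $\Sym^3X$, and $k$ has genus at most~$1$. By Lemma~\ref{kernel}, the cubes $x^3$ span a subspace $Y$ of dimension~$N$, on which the form given by $K$ is positive definite.

We claim that the projection onto $Y$ lies in~$\A$. The character table of $\B$~\cite{atlas} gives
$$\Sym^3X=2\cdot\underline{4371}\oplus\underline{63532485}\oplus\underline{356054375}\oplus\underline{13508418144}.$$
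Comparing dimensions, $Y^\perp=\underline{4371}\oplus\underline{356054375}$. The equivariant maps $X\to\Sym^3X$ are spanned by the two maps given by $(y,\cdot)(\cdot,\cdot)$ and $Q(y,\cdot,\cdot,\cdot)$. So every equivariant endomorphism of the $\underline{4371}$-isotypic part lies in~$\A$.

Let $\Pi$ be the projection of $X\otimes X$ onto $\{\hat u:u\in U_0\}$. By (\ref{lin}), $G=\Pi_{12}+\Pi_{13}+\Pi_{23}$ lies in~$\A$. On $\Sym^3X$ it has the same non-zero eigenvalues as $1+2J$, where $J$ is the compression of the transposition $(13)$ to the image of $\Pi_{12}$. Since $\tr J=b$ and $\tr J^2=b^2/d$, we get
$$\tr G=bd+2b=420923115,\qquad\tr G^2=bd+4b+4b^2/d>4.29\cdot10^8.$$
We have $0\le G\le3$, and $G$ kills the largest constituent because its rank is at most~$bd$. Let $g_1$ and $g_2$ be its eigenvalues on $\underline{63532485}$ and $\underline{356054375}$. If $g_2=0$, then $\tr G\le3(63532485+2d)$, which is false. If $g_1=g_2$, then $g_1<1.004$ and $\tr G^2\le1.004\tr G+18d<4.23\cdot10^8$, which is also false. So the projection onto $\underline{356054375}$ lies in $\A$, and the claim follows.

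Let $K_Y\in\A$ be the compression of $K$ to~$Y$. The operator $c$ which equals $K_Y^{-1/2}$ on $Y$ and $0$ on $Y^\perp$ is a real polynomial in~$K_Y$. Put $\epsilon_x=K_Y^{1/2}x^3$ and $M(u)=\frac1{192}c^Tk(u_0)c$, where $u_0$ is the $U_0$-component of~$u$. For $V$ we use the same expression in the generators of~$\A$. The formula for $M^\natural$ is Lemma~\ref{kernel}. \eop

\bigskip\noindent
{\it Third step: identification of $V$.}

\begin{prop}\label{two}
The algebra $V$ contains two axes with product zero.
\end{prop}
\Pf We work in the real form of $V^\tau$. First we show that $Q(y)\le15$ for all unit vectors $y\in X$. Let $y$ be a maximum, with value $\mu>0$. Then $[y,y]y=\mu y$. By (\ref{jac}), $\frac3{2\mu}[y,y]$ is a Virasoro element of central charge $21/(2\mu)$, and $y$ is a highest weight vector of weight $\frac32$ for it. If $\mu>15$, the central charge is less than $\frac7{10}$. By unitarity~\cite{FQS} it is then $\frac12$, and the highest weight $\frac32$ is impossible.

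The $U_0$-component $[y,y]_0$ has squared norm $\frac{112}3Q(y)-\frac{784}{47}$. Hence $|[y,y]_0|\le\varrho$, where $\frac3{112}\varrho^2=\frac{684}{47}$, with equality exactly when $Q(y)=15$.

By Propositions~\ref{comm} and~\ref{ops}, the real symmetric operators $M(u)$ for $V$ commute. Write $M(u)=\sum_p(p,u)\pi_p$ with finitely many $p\in U_0$ and orthogonal projections $\pi_p$ of sum~$1$. Let $\iota:X\to\Sym^3X$ be the combination of the two maps in the proof of Proposition~\ref{ops} which for $\V$ equals $y\mapsto N^{-1/2}\sum_{\pm x}(x,y)\epsilon_x$. The operators $\rho_p=\iota^T\pi_p\iota$ on $X$ are positive semidefinite. Put $w_p=\tr\rho_p$. We claim that, for $u$, $v\in U_0$,
\begin{equation}\label{mom}
\begin{gathered}
\sum_p\rho_p=\tfrac1d\,{\rm id},\qquad\sum_pw_p\,p=0,\qquad\sum_p(p,[\rho_p])=\varrho^2,\\
\sum_pw_p\,(p,u)(p,v)=\tfrac{\varrho^2}b\,(u,v).
\end{gathered}
\end{equation}
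For $\V$ the non-zero $\rho_p$ are $xx^T/N$, with $p=[x,x]_0$. There (\ref{mom}) follows from the irreducibility of $X$ and~$U_0$. The left-hand sides are $\iota^T\iota$ and contractions of $\iota^TM(u)\iota$ and $\iota^TM(u)M(v)\iota$. By Lemma~\ref{one}\,(c), $M(u)\iota$ has genus at most~$1$. So each of them has genus at most $5$ and at most two legs, and Proposition~\ref{closed} proves the claim. The same proposition gives $\dim X=d$ and $\dim U_0=b$ for~$V$.

Diagonalizing the $\rho_p$ gives a probability distribution on pairs $(p,y)$, with $y$ a unit vector. We make it invariant under $y\mapsto-y$. By (\ref{mom}), both $|p|^2$ and $(p,[y,y]_0)$ have mean~$\varrho^2$. Since $|[y,y]_0|\le\varrho$, the mean of $|p-[y,y]_0|^2$ is at most zero. Thus $p=[y,y]_0$ and $Q(y)=15$ on the support.

Each such $y$ is a maximum of $Q$, so $[y,y]y=15y$ and $[y,y]^2=20[y,y]$. It follows that the vector $a_y$ defined by (\ref{axis}) is an idempotent of norm~$1$. By unitarity it is an axis.

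Choose $y$ and $y'$ independently, and define $s$ and $m=\frac{21}{47}+\frac3{112}(p,p')$ as before. By (\ref{mom}), $s$ has mean $0$ and variance $1/d$, while $m$ has mean $\frac{21}{47}$ and variance $(\frac{684}{47})^2/b$. They are uncorrelated by the sign symmetry. By (\ref{inner}), $\ell=256(a_y,a_{y'})$ has mean $\frac{384}{47}$ and variance less than $3.1$. So $(\ell-6)(\ell-13)$ has negative mean, and $6<\ell<13$ for some pair.

By Sakuma's theorem~\cite{Sa}, $\ell\in\{0,4,5,6,8,13,32,256\}$ for any two axes, and $\ell=8$ means that they generate the algebra of type~$4A$. This algebra contains two axes with product zero. \eop

\begin{prop}\label{orb}
A strongly rational self-dual vertex operator algebra $V$ of central charge $24$ with $V_1=0$ which contains two axes with product zero is isomorphic to~$\V$.
\end{prop}
\Pf Let $e_1$, $e_2$ be the two Ising vectors and $g=\tau_1\tau_2$ the product of their commuting involutions. Lemma~\ref{one} does not use positivity, so we may apply it with $e=e_1$. On $V_2$, the involution $\tau_2$ is a cubic polynomial in multiplication by $e_2\in U$. For $j\le3$, the trace on $V_2$ of $\tau_1$ times the multiplications by $u_1,\ldots,u_j\in U$ has genus at most~$1$, and hence genus~$0$. Its value at $u_i=e_2$ therefore depends only on the Virasoro relations. Thus $g$ has the same trace on $V_2$ as for $\V$, namely~$276$.

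Let $T(z)=q^{-1}+276q+\cdots$, with $q=e^{2\pi iz}$, be the graded trace of~$g$. By~\cite{EMS}, $T(-1/z)$ is a non-zero multiple of the character of the irreducible $g$-twisted module. The weights of this module lie in $\rho+\frac12{\bf Z}$, with lowest weight $\rho\in\frac14{\bf Z}$. On the imaginary axis $|T|\le j-744$, so $\rho\ge0$. Let
$$t(z)=\Delta(z)/\Delta(2z)=q^{-1}-24+276q-\cdots$$
be the Hauptmodul of $\Gamma_0(2)$. It satisfies $t(-1/z)=4096/t(z/2)$.

Suppose that $\rho\notin\frac12{\bf Z}$. Then $T^2$ is a Laurent polynomial in~$t$. It has odd order at $t=0$, and even order at all other points except possibly the elliptic point $t=-64$. With the known coefficients this gives
$$T=(1+64/t)^{1/2}(t-8+768/t).$$
But then $T(-1/z)$ is a multiple of $q^{-3/4}(1-\frac{140}3q^{1/2}+\cdots)$, which is impossible for a character.

So $\rho\in\frac12{\bf Z}$, and $T=t+24+c/t^2$ for some~$c$. If $c\ne0$, then $T(-1/z)$ is a multiple of $q^{-1}(1-48q^{1/2}+\cdots)$, which is again impossible. Hence $T=t+24$ and $\rho=1$.

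By~\cite{EMS}, the orbifold of $V$ by $g$ is a strongly rational self-dual vertex operator algebra with weight~$1$ space of dimension~$24$. By~\cite{DM} it is the Leech lattice vertex operator algebra. The involution whose orbifold returns $V$ acts as $-1$ on the weight~$1$ space, because $V_1=0$. All lifts of $-1$ are conjugate~\cite{DGH}, so $V\cong\V$. \eop

Theorem~\ref{monster} follows from Propositions~\ref{two} and~\ref{orb}.

Now let $W$ be as in Theorem~\ref{main}. The even part of $W\otimes F$ is unitary, and it extends to a strongly rational self-dual vertex operator algebra $V$ of the form~(\ref{dec}). The characters of the three modules $W_{(i)}$ are determined by $\dim W_{1/2}$ and $\dim W_1$ (see \cite{H1,HM} for both facts). They therefore agree with those for $\VB$, and $V_1=0$. By Theorem~\ref{monster}, $V\cong\V$.

All Ising vectors of $\V$ are conjugate (\cite{H2}, Lemma~3). So $W_{(0)}$ and its module $W_{(1)}$ are isomorphic to the even and odd parts of~$\VB$. A simple current extension is unique up to isomorphism, and hence $W\cong\VB$. The automorphism group is then given by \cite{H2}, Theorem~1. \eop

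\small
\begin{thebibliography}{IPSS}

\bibitem[BG]{BG} B.~Bakker and S.~Grushevsky, {\it The asymptotic slopes of $\overline{\cal M}_g$ and $\overline{\cal A}_g$}, arXiv:2612.02343.

\bibitem[CC]{CC} S.~Carpi and G.~Codogni, {\it Vertex operator algebras, partition functions and Teichm\"uller modular forms}, arXiv:2605.26972.

\bibitem[Atl]{atlas} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker and R.~A. Wilson, {\it Atlas of finite groups}, Oxford, 1985.

\bibitem[CF]{CF} R.~Curto and L.~Fialkow, {\it Solution of the truncated complex moment problem for flat data}, Mem. Amer. Math. Soc. 119 (1996).

\bibitem[DGT]{DGT} C.~Damiolini, A.~Gibney and N.~Tarasca, {\it Conformal blocks from vertex algebras and their connections on $\overline{\cal M}_{g,n}$}, Geom. Topol. 25 (2021); {\it On factorization and vector bundles of conformal blocks from vertex algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

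\bibitem[DGH]{DGH} C.~Dong, R.~Griess and G.~H\"ohn, {\it Framed vertex operator algebras, codes and the Moonshine module}, Comm. Math. Phys. 193 (1998).

\bibitem[DGL]{DGL} C.~Dong, R.~Griess and C.~H. Lam, {\it Uniqueness results for the moonshine vertex operator algebra}, Amer. J. Math. 129 (2007).

\bibitem[DM]{DM} C.~Dong and G.~Mason, {\it Holomorphic vertex operator algebras of small central charge}, Pacific J. Math. 213 (2004).

\bibitem[EMS]{EMS} J.~van Ekeren, S.~M\"oller and N.~Scheithauer, {\it Construction and classification of holomorphic vertex operator algebras}, J. Reine Angew. Math. 759 (2020).

\bibitem[FP]{FP} G.~Farkas and M.~Popa, {\it Effective divisors on $\overline{\cal M}_g$, curves on K3 surfaces, and the slope conjecture}, J. Algebraic Geom. 14 (2005).

\bibitem[FLM]{FLM} I.~Frenkel, J.~Lepowsky and A.~Meurman, {\it Vertex operator algebras and the Monster}, Academic Press, 1988.

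\bibitem[FQS]{FQS} D.~Friedan, Z.~Qiu and S.~Shenker, {\it Details of the non-unitarity proof for highest weight representations of the Virasoro algebra}, Comm. Math. Phys. 107 (1986).

\bibitem[Gui]{Gui} B.~Gui, {\it Convergence of sewing conformal blocks}, arXiv:2011.07450.

\bibitem[Hi]{Hi} D.~G. Higman, {\it A monomial character of Fischer's baby monster}, Proc. Conf. on Finite Groups, Academic Press, 1976.

\bibitem[H1]{H1} G.~H\"ohn, {\it Selbstduale Vertexoperatorsuperalgebren und das Babymonster}, Bonner Math. Schriften 286 (1996).

\bibitem[H2]{H2} G.~H\"ohn, {\it The group of symmetries of the shorter Moonshine module}, arXiv:math/0210076.

\bibitem[H3]{H3} G.~H\"ohn, {\it Conformal designs based on vertex operator algebras}, Adv. Math. 217 (2008).

\bibitem[HLY]{HLY} G.~H\"ohn, C.~H. Lam and H.~Yamauchi, {\it McKay's $E_6$ observation on the largest Fischer group}, Comm. Math. Phys. 310 (2012).

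\bibitem[HM]{HM} G.~H\"ohn and S.~M\"oller, {\it Classification of self-dual vertex operator superalgebras of central charge at most 24}, arXiv:2303.17190.

\bibitem[IPSS]{IPSS} A.~A. Ivanov, D.~V. Pasechnik, \'A.~Seress and S.~Shpectorov, {\it Majorana representations of the symmetric group of degree 4}, J. Algebra 324 (2010).

\bibitem[LY]{LY} C.~H. Lam and H.~Yamauchi, {\it A characterization of the moonshine vertex operator algebra by means of Virasoro frames}, Int. Math. Res. Not. (2007).

\bibitem[Ma]{Ma} A.~Matsuo, {\it Norton's trace formulae for the Griess algebra of a vertex operator algebra with larger symmetry}, Comm. Math. Phys. 224 (2001).

\bibitem[PSV]{PSV} D.~Plaumann, B.~Sturmfels and C.~Vinzant, {\it Quartic curves and their bitangents}, J. Symbolic Comput. 46 (2011).

\bibitem[Sa]{Sa} S.~Sakuma, {\it 6-transposition property of $\tau$-involutions of vertex operator algebras}, Int. Math. Res. Not. (2007).

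\bibitem[Tu]{Tu} M.~Tuite, {\it On the relationship between monstrous moonshine and the uniqueness of the Moonshine module}, Comm. Math. Phys. 166 (1995).

\bibitem[Ya]{Ya} H.~Yamauchi, {\it 2A-orbifold construction and the baby-monster vertex operator superalgebra}, J. Algebra 284 (2005).

\end{thebibliography}
\end{document}
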